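\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Om{\Omega}
\def\om{\omega}
\def\eps{\varepsilon}
\def\Hn{\mathcal H^{n-1}}

\title{Sharp Wulff and Sobolev inequalities outside convex sets via mass transport, and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the best constant in the isoperimetric inequality outside an arbitrary convex obstacle in $\R^n$, for every convex surface tension and every adhesion energy in the partial wetting regime, and we describe the cases of equality. For Euclidean area, these results are due to Choe, Ghomi and Ritor\'e, to Fusco and Morini, and to Fusco, Julin, Morini and Pratelli. We also prove a stability estimate with optimal exponent and a constant independent of the obstacle, which appears to be new even for Euclidean area. The proof applies Nguyen's transport inequality for half spaces in a finite sequence of convex cells, chosen so that the terms on interior walls cancel. The method also gives, outside convex sets and for any norm, the best constants in the Sobolev, Sobolev trace and Gagliardo-Nirenberg inequalities.
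\end{abstract}

\section{Introduction}

Choe, Ghomi and Ritor\'e \cite{CGR} showed that a convex obstacle never helps to enclose volume more than a flat wall does. If $C\subset\R^n$ is closed and convex with nonempty interior, then every set $E\subset \R^n\setminus C$ of finite volume satisfies
\begin{equation}\label{eq:CGR}
P(E;\R^n\setminus C)\geq n\Big(\frac{\kappa_n}2\Big)^{\frac1n}|E|^{\frac{n-1}n},
\end{equation}
where $\kappa_n$ is the volume of the Euclidean unit ball. The extremal sets are half balls standing on a flat part of $\partial C$; for nonsmooth $C$ this was proved by Fusco and Morini \cite{FM}.

The proof in \cite{CGR} passes through a bound for the total curvature of the free boundary. Liu, Wang and Weng \cite{LWW} gave another proof by the ABP method. Fusco, Julin, Morini and Pratelli \cite{FJMP} extended \eqref{eq:CGR} to the capillary energy with constant contact angle, and Chen and Lan \cite{CL} derived capillary Sobolev inequalities from that extension. These arguments depend on estimates for the spherical measure of unions of normal cones, and so on the rotational symmetry of Euclidean area.

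Our purpose is to answer two questions. What replaces \eqref{eq:CGR} when area is replaced by the surface energy of a crystal? And must a set which is almost extremal be close to an extremal one, at the optimal rate? Inside a convex cone the anisotropic inequality is known \cite{CRS}, and stability is known in $\R^n$ \cite{FMP} and on a flat wall \cite{PP}. Outside a general convex set, to our knowledge, the first question had been answered only for surface tensions that reduce to Euclidean area by an affine change of variables, and the second was open even for \eqref{eq:CGR}.

Throughout, $n\geq2$, the set $C\neq\R^n$ is closed and convex with nonempty interior, and
$$\Om=\R^n\setminus C.$$
A point of $\partial C$ is \emph{regular} if $C$ has only one supporting hyperplane there. Almost every point is regular, and $\nu_C$ denotes the outer unit normal of $C$. Let $K$ be a convex body, not necessarily smooth or symmetric, with support function $h_K(\nu)=\max_{\xi\in K}\xi\cdot\nu$. Let $\sigma$ be a bounded Borel function on $\partial C$.

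We call $E\subset\Om$ \emph{admissible} if it has finite perimeter in $\R^n$ and $0<|E|<\infty$. We write $\partial^*E$ for its reduced boundary, $\nu_E$ for its outer normal, and $W_E=\partial^*E\cap\partial C$ for the wetted region, on which $\nu_E=-\nu_C$ almost everywhere. The energy of $E$ is
$$J(E)=\int_{\partial^*E\cap\Om}h_K(\nu_E)\,d\Hn-\int_{W_E}\sigma\,d\Hn .$$
For a unit vector $\nu$ and $s\in\R$, consider the cap
$$K(\nu,s)=\{\xi\in K:\ \xi\cdot\nu\geq s\},$$
whose \emph{base} is $K\cap\{\xi\cdot\nu=s\}$. On a flat wall with normal $\nu$ and constant adhesion $s$, this cap is the equilibrium shape found by Winterbottom \cite{Win}. Put
\begin{equation}\label{eq:m}
m=\operatorname*{ess\,inf}_{x\in\partial C}\,\big|K(\nu_C(x),\sigma(x))\big| .
\end{equation}
We assume $0<m<|K|$, which excludes complete wetting and complete drying.

\begin{theorem}\label{thm:main}
Every admissible set $E$ satisfies
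\begin{equation}\label{eq:main}
J(E)\geq n\,m^{\frac1n}|E|^{\frac{n-1}n}.
\end{equation}
The constant is the best possible for each choice of $K$, $C$ and $\sigma$. Equality holds if and only if, up to a null set, $E=x_0+rK(\nu,s)$ with $r>0$ and $|K(\nu,s)|=m$, the base of $E$ lies in $\partial C$, and $\sigma=s$ almost everywhere on this base.
\end{theorem}

If $\sigma=0$ and $K=-K$, then $m=|K|/2$. So \eqref{eq:CGR} holds for every norm, with $|K|$ in place of $\kappa_n$. If $K$ is the Euclidean ball and $\sigma$ is constant, we recover the inequality of \cite{FJMP}.

To state the stability result, define the deficit
$$\delta(E)=\frac{J(E)}{n\,m^{1/n}|E|^{(n-1)/n}}-1 .$$

\begin{theorem}\label{thm:stab}
Let $E$ be admissible and $r=(|E|/m)^{1/n}$. There are a regular point $x_1\in\partial C$, with normal $\nu$, and a set $E^*=x_0+rK(\nu,s)$ of volume $|E|$, whose base lies in the tangent hyperplane to $C$ at $x_1$, such that
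\begin{equation}\label{eq:stab}
\Big(\frac{|E\triangle E^*|}{|E|}\Big)^2\leq A_1\,\delta(E),
\qquad
r^{1-n}\int_{W_E}|\nu_C-\nu|\,d\Hn\leq A_2\,\delta(E).
\end{equation}
Here $A_1$ depends only on $n$ and $m/|K|$, and $A_2$ only on $K$ and $m$.
\end{theorem}

Neither exponent can be improved, already for the Euclidean ball and $\sigma=0$. For the first, take half of an ellipsoid with semi-axes $1+\eps,1,\dots,1$ on a flat wall. Its deficit has order $\eps^2$ and its distance to half balls has order $\eps$. For the second, let $C$ be a wedge of opening $\pi-\eps$ and let $E$ be the part outside $C$ of a unit ball centered on the edge. Both sides then have order $\eps$.

We turn to functional inequalities. Let $\|\cdot\|$ be a norm on $\R^n$. Gradients are measured in the dual norm, so that $\|\nabla f\|_{L^p(\Om)}^p=\int_\Om\|\nabla f\|_*^p\,dx$. For $1<p<n$ set
$$q=\frac p{p-1},\qquad p^\sharp=\frac{p(n-1)}{n-p},\qquad \beta=\frac{n-p}{p-1},\qquad y(\nu)=\int_{\{\xi\cdot\nu>1\}}\|\xi\|^{-(n-1)q}\,d\xi .$$

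\begin{theorem}\label{thm:trace}
For every $f\in C_c^1(\R^n)$,
\begin{equation}\label{eq:trace}
\|\nabla f\|_{L^p(\Om)}\geq \inf_{x}\big(\beta^n\,y(\nu_C(x))\big)^{\frac1{(n-1)q}}\ \|f\|_{L^{p^\sharp}(\partial C)},
\end{equation}
where $x$ ranges over the regular points of $\partial C$. The constant is the best possible for each $C$.
\end{theorem}

When $C$ is a half space, this is Nazaret's theorem \cite{Naz}. The Sobolev and Gagliardo-Nirenberg inequalities in $\Om$ are treated in Theorem \ref{thm:GN}, which also allows monomial weights when the obstacle is a cylinder.

Our method comes from Nguyen's proof \cite[Lemmas 2.1 and 4.3]{Ng} of sharp weighted inequalities on half spaces, which develops the transport arguments of Gromov \cite{Gro} and of Cordero-Erausquin, Nazaret and Villani \cite{CNV}. In that proof the Brenier map takes values in a half space parallel to the domain, and this gives a sign to the term produced on the wall by integration by parts. The weight enters the arithmetic-geometric inequality as a fractional number of extra eigenvalues.

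Outside a convex set, a single Brenier map gives no such sign. We therefore remove from $\Om$ one supporting half space of $C$ after another, and each time we remove from the target a parallel half space carrying the same mass. The terms on interior walls cancel. The unused part of the target is a convex set of known mass, and this controls the term on $\partial C$. Matching parallel cuts by volume goes back to the proof of the Brunn-Minkowski inequality by Hadwiger and Ohmann \cite{HO}.

We shall use the following known results. If $F$ and $G$ are nonnegative integrable functions with the same positive integral, there is a convex function $\varphi$ whose gradient pushes $F\,dx$ to $G\,dx$ \cite{Bre}. By \cite{McC},
\begin{equation}\label{eq:MA}
F=G(\nabla\varphi)\det D_A^2\varphi\qquad F\,dx\text{-almost everywhere},
\end{equation}
where $D^2_A\varphi$ is the absolutely continuous part of the Hessian. If $G$ is supported in a compact convex set $D$, we may take $\varphi$ finite on $\R^n$ with $\nabla\varphi\in D$ almost everywhere, by replacing it with $\sup_{\xi\in D}(x\cdot\xi-\varphi^*(\xi))$.

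For a convex body $M$ and a set $E$ of finite perimeter and volume, let $P_M(E)=\int_{\partial^*E}h_M(\nu_E)\,d\Hn$. This does not change when $M$ is translated. The Wulff inequality states that $P_M(E)\geq n|M|^{1/n}|E|^{(n-1)/n}$. Figalli, Maggi and Pratelli \cite[Theorem 1.1]{FMP} proved that, if $|E|=|M|$, then
\begin{equation}\label{eq:FMP}
\min_{x\in\R^n}|E\triangle(x+M)|\leq A(n)\,|M|\,\Big(\frac{P_M(E)}{n|M|}-1\Big)^{1/2}.
\end{equation}

Section 2 contains the transport lemma and the proofs of Theorems \ref{thm:main} and \ref{thm:stab}. In Section 3 we obtain Theorem \ref{thm:trace}, an affine invariant strengthening of \eqref{eq:CGR}, and an inequality for two obstacles. Section 4 deals with weights and with the Gagliardo-Nirenberg inequalities.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:stab}}

Everything rests on the next lemma. In it $C$ is a polyhedron, possibly unbounded,
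\begin{equation}\label{eq:poly}
C=\bigcap_{j=1}^l\{x\cdot\nu_j\leq b_j\},
\end{equation}
with unit vectors $\nu_j$ and distinct hyperplanes $H_j=\{x\cdot\nu_j=b_j\}$.

\begin{lemma}\label{lem:key}
Let $u\in C_c^1(\R^n)$ be nonnegative and $F=u^{n/(n-1)}$. Let $G\geq0$ be a bounded Borel function with bounded support, and assume $\int_\Om F<\int_{\R^n}G$. Then there are real numbers $c_1,\dots,c_l$ and a bounded map $T:\Om\to\R^n$ such that, with $Q=\bigcap_j\{\xi\cdot\nu_j\leq c_j\}$, the map $T$ pushes $F\mathbf 1_\Om\,dx$ to $G\mathbf 1_{\R^n\setminus Q}\,d\xi$ and
\begin{equation}\label{eq:key}
n\int_{\R^n\setminus Q}G^{1-\frac1n}\,d\xi+\sum_{j=1}^lc_j\int_{C\cap H_j}u\,d\Hn\leq-\int_\Om\nabla u\cdot T\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Consider the convex cells
\begin{align*}
R_j&=\{x:\ x\cdot\nu_j>b_j,\ \ x\cdot\nu_i<b_i\text{ for all }i<j\},\\
D_j&=\{\xi:\ \xi\cdot\nu_j\geq c_j,\ \ \xi\cdot\nu_i\leq c_i\text{ for all }i<j\}.
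\end{align*}
Up to null sets, the $R_j$ partition $\Om$ and the $D_j$ partition $\R^n\setminus Q$. We choose $c_1,c_2,\dots$ in turn so that $\int_{D_j}G=\int_{R_j}F$. This is possible: as $c_j$ decreases, $\int_{D_j}G$ passes continuously from $0$ to $\int G-\sum_{i<j}\int_{R_i}F$, and the latter exceeds $\int_{R_j}F$.

We claim that $T$ can be defined on $R_j$ so that
\begin{equation}\label{eq:cell}
n\int_{D_j}G^{1-\frac1n}\leq-\int_{R_j}\nabla u\cdot T-c_j\int_{\partial R_j\cap H_j}u+\sum_{i<j}c_i\int_{\partial R_j\cap H_i}u .
\end{equation}
If $\int_{R_j}F=0$, then $u$ vanishes on $\overline{R_j}$; we take $T=0$, and every term is zero. Otherwise let $T=\nabla\varphi$ be the Brenier map from $F\mathbf1_{R_j}$ to $G\mathbf1_{D_j}$, with $\nabla\varphi$ taking values in a compact convex subset of $D_j$. By \eqref{eq:MA} and the arithmetic-geometric inequality,
\begin{equation}\label{eq:amgm}
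n\int_{D_j}G^{1-\frac1n}=n\int_{R_j}G(\nabla\varphi)^{-\frac1n}F=n\int_{R_j}u\,(\det D_A^2\varphi)^{\frac1n}\leq\int_{R_j}u\,\operatorname{Tr}D_A^2\varphi .
\end{equation}

Let $\varphi_\eps$ be a mollification of $\varphi$. As $D_j$ is convex, $\nabla\varphi_\eps\in D_j$ everywhere. The outer normal of $R_j$ is $-\nu_j$ on $H_j$, and it is $\nu_i$ on $H_i$ for $i<j$. Hence the divergence theorem gives
$$\int_{R_j}u\,\Delta\varphi_\eps\leq-\int_{R_j}\nabla u\cdot\nabla\varphi_\eps-c_j\int_{\partial R_j\cap H_j}u+\sum_{i<j}c_i\int_{\partial R_j\cap H_i}u .$$
As $\eps\to0$, we have $0\leq\Delta\varphi_\eps\to\operatorname{Tr}D_A^2\varphi$ and $\nabla\varphi_\eps\to\nabla\varphi$ almost everywhere. Fatou's lemma and dominated convergence, together with \eqref{eq:amgm}, prove \eqref{eq:cell}.

Now sum \eqref{eq:cell} over $j$. Consider a point $x\in H_i$ which lies on none of the other hyperplanes. If $x\cdot\nu_{i'}>b_{i'}$ for some $i'<i$, then $x$ is interior to a cell and contributes to no boundary term. Otherwise $R_i$ lies on one side of $H_i$ near $x$, and contributes $-c_iu(x)$. If $x\notin C$, the other side belongs to exactly one cell $R_j$, with $j>i$, which contributes $+c_iu(x)$. If $x\in C$, the other side belongs to $C$. The boundary terms therefore add up to $-\sum_ic_i\int_{C\cap H_i}u$, and \eqref{eq:key} follows.
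\end{proof}

A general obstacle is approximated as follows. Take a sequence of regular points which is dense in $\partial C$, and let $C_l$ be the intersection of the supporting half spaces at the first $l$ of them. The polyhedra $C_l$ decrease to $C$. Locally, their boundaries are graphs of concave functions which converge uniformly, so the gradients converge boundedly almost everywhere. Thus
\begin{equation}\label{eq:approx}
\int_{\partial C_l}\phi(x,\nu_{C_l})\,d\Hn\longrightarrow\int_{\partial C}\phi(x,\nu_C)\,d\Hn\qquad\text{for }\phi\in C_c(\R^n\times S^{n-1}).
\end{equation}

Both theorems will be deduced from the next statement, in which no adhesion energy appears.

\begin{proposition}\label{prop:Q}
Let $K$ be a convex body and let $E\subset\Om$ be admissible, with $|E|<|K|$. There is a convex body $Q\subset K$ with $|Q|=|K|-|E|$ such that
\begin{equation}\label{eq:Q}
n|E|+\int_{W_E}h_Q(\nu_C)\,d\Hn\leq\int_{\partial^*E\cap\Om}h_K(\nu_E)\,d\Hn .
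\end{equation}
\end{proposition}

\begin{proof}
Let $0\leq u\in C_c^1(\R^n)$ satisfy $v:=\int_\Om u^{n/(n-1)}<|K|$. If $C$ is a polyhedron, apply Lemma \ref{lem:key} with $G=\mathbf1_K$, and replace $Q$ by $Q\cap K$. Then $h_Q(\nu_j)\leq c_j$, and $T\in K$ almost everywhere on $\Om\cap\{u>0\}$. Hence
\begin{equation}\label{eq:Qu}
nv+\int_{\partial C}u\,h_Q(\nu_C)\,d\Hn\leq\int_\Om h_K(-\nabla u)\,dx,\qquad Q\subset K,\quad |Q|=|K|-v .
\end{equation}
By Blaschke's theorem, any sequence of convex bodies in $K$ has a subsequence along which the support functions converge uniformly and the volumes converge to that of the limit set. We use this in each of the three limits below. First, by \eqref{eq:approx}, a body $Q$ satisfying \eqref{eq:Qu} exists for every obstacle $C$.

Next let $E$ be bounded. The boundary of $\Om$ is locally Lipschitz. So there are smooth functions $0\leq u_i\leq1$ on $\R^n$, supported in a fixed ball, with $u_i\to\mathbf1_E$ in $L^1(\Om)$ and $\int_\Om|\nabla u_i|\to P(E;\Om)$. Their traces converge to $\mathbf1_{W_E}$ in $L^1(\partial C)$, and by Reshetnyak's continuity theorem $\int_\Om h_K(-\nabla u_i)$ converges to the right side of \eqref{eq:Q}; see \cite[Theorems 3.88 and 2.39]{AFP}. This proves \eqref{eq:Q} for bounded sets.

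Finally, for unbounded $E$, apply the result to $E\cap B_t$, where $B_t$ is the Euclidean ball of radius $t$. Let $t\to\infty$ along radii for which $\Hn(E\cap\partial B_t)\to0$.
\end{proof}

For a unit vector $\nu$, let $s(\nu)$ be the unique number with $|K(\nu,s(\nu))|=m$, and write $M_\nu=K(\nu,s(\nu))$. By \eqref{eq:m},
\begin{equation}\label{eq:sigma}
\sigma\leq s(\nu_C)\quad\text{almost everywhere on }\partial C .
\end{equation}

\emph{Proof of inequality \eqref{eq:main} and of its optimality}: After a common dilation of $E$ and $C$, which carries $\sigma$ along and preserves $m$ and $\delta(E)$, we may assume $|E|=m$. Let $Q$ be given by Proposition \ref{prop:Q}. The cap $K(\nu,h_Q(\nu))$ does not meet the interior of $Q$, so its volume is at most $m$. Therefore
$$\tau(\nu):=h_Q(\nu)-s(\nu)\geq0\qquad\text{for every }\nu .$$
From \eqref{eq:Q} and \eqref{eq:sigma} we get
\begin{equation}\label{eq:remainder}
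nm\,\delta(E)=J(E)-nm\geq\int_{W_E}\tau(\nu_C)\,d\Hn\geq0,
\end{equation}
which proves \eqref{eq:main}.

For optimality, choose a regular point $x\in\partial C$ which is a Lebesgue point of $\sigma$. Put $\nu=\nu_C(x)$, $s=\sigma(x)$ and $m'=|K(\nu,s)|$. We can arrange that $m\leq m'<|K|$, with $m'$ as close to $m$ as we wish. Let $E_t=(x+t(K-s\nu))\setminus C$. As $t\to0$, the boundaries of $t^{-1}(C-x)+s\nu$ converge locally to the hyperplane $\{\xi\cdot\nu=s\}$, as graphs with Lipschitz constants tending to $0$. This hyperplane meets the interior of $K$. Hence $t^{-n}|E_t|\to m'$ and $t^{1-n}J(E_t)\to P_{K(\nu,s)}(K(\nu,s))=nm'$. So the best constant is at most $n(m')^{1/n}$. \qed

\medskip
The remainder in \eqref{eq:remainder} is useful because $\tau$ can be small only near one direction. Before proving this we normalize $K$.

Replacing $K$ by $K+z$ and $\sigma$ by $\sigma+z\cdot\nu_C$ changes neither $J$ nor $m$, since $\int_{\partial^*E}\nu_E=0$. Applying an invertible linear map $L$ to $E$, $C$ and $K$, and assigning to $Lx$ the adhesion $\sigma(x)/|L^{-T}\nu_C(x)|$, multiplies $J$, $m$ and all volumes by $|\det L|$. So we may assume
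$$B_1\subset K\subset B_\rho .$$
For the first estimate in \eqref{eq:stab}, which is affine invariant, John's theorem allows $\rho=n$. For the second we use only translations and dilations, and $\rho$ depends on $K$. In the rest of this section, $A$ denotes positive constants depending only on $n$, $\rho$ and $m/|K|$.

Every hyperplane section of $K$ has area at most $A$. Also $K(\nu,s)\subset K(\nu',s-\rho|\nu-\nu'|)$. It follows that
\begin{equation}\label{eq:lip}
|s(\nu)-s(\nu')|\leq\rho|\nu-\nu'|,\qquad |M_\nu\triangle M_{\nu'}|\leq A|\nu-\nu'| .
\end{equation}
The following lemma gives the converse bound.

\begin{lemma}\label{lem:caps}
For every unit vector $\nu_0$, the body $K$ contains a ball of radius $r_0\geq1/A$ centered on the base of $M_{\nu_0}$. Moreover $|\nu-\nu_0|\leq A\,|M_\nu\triangle M_{\nu_0}|$ for every unit vector $\nu$.
\end{lemma}

\begin{proof}
Define $r_0\in(0,1)$ by $(1-r_0)^n|K|=\max\{m,|K|-m\}$. The body $(1-r_0)K$ is too large to lie strictly on one side of the hyperplane $\{\xi\cdot\nu_0=s(\nu_0)\}$. So it contains a point $z$ of this hyperplane, and $z+B_{r_0}\subset K$ by convexity.

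By rotational symmetry of the ball,
$$\int_{M_{\nu_0}\cap(z+B_{r_0})}(\xi-z)\,d\xi=t_0\nu_0,\qquad\int_{M_\nu\cap(z+B_{r_0})}(\xi-z)\,d\xi=t\nu,$$
where $t\geq0$ and $t_0=\kappa_{n-1}r_0^{n+1}/(n+1)$. Hence
$$t_0|\nu_0-\nu|\leq|t_0\nu_0-t\nu|+|t-t_0|\leq2|t_0\nu_0-t\nu|\leq2r_0|M_\nu\triangle M_{\nu_0}| ,$$
as required.
\end{proof}

\emph{Proof of Theorem \ref{thm:stab} and of the equality case in Theorem \ref{thm:main}}: We keep $|E|=m$, and write $\delta=\delta(E)$ and $W=W_E$.

\emph{Step 1: the wetted region is almost flat.} Let $\nu_0$ minimize the continuous function $\tau$ on the sphere, and put $M=M_{\nu_0}$ and $s_0=s(\nu_0)$. The sets $M_\nu$ and $K\setminus Q$ have the same volume, and $M_\nu\cap Q$ lies in a slab of width $\tau(\nu)$. Thus
$$|M_\nu\triangle(K\setminus Q)|=2|M_\nu\cap Q|\leq A\tau(\nu).$$
The same holds for $\nu_0$, and $\tau(\nu_0)\leq\tau(\nu)$. Lemma \ref{lem:caps} then gives $|\nu-\nu_0|\leq A\tau(\nu)$. By \eqref{eq:remainder},
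\begin{equation}\label{eq:flat}
\int_W|\nu_C-\nu_0|\,d\Hn\leq A\delta .
\end{equation}

\emph{Step 2: the set is close to a translate of $M$.} Since $h_M(-\nu_0)=-s_0$, estimate \eqref{eq:lip} gives $h_M(-\nu)\leq-s(\nu)+2\rho|\nu-\nu_0|$. We integrate this over $W$ and use \eqref{eq:flat} to obtain
\begin{equation}\label{eq:PM}
P_M(E)+\int_{\partial^*E\cap\Om}(h_K-h_M)(\nu_E)+\int_W\big(s(\nu_C)-\sigma\big)\leq J(E)+A\delta\leq nm+A\delta .
\end{equation}
Both integrands are nonnegative. By \eqref{eq:FMP}, after a common translation of $E$ and $C$,
\begin{equation}\label{eq:close}
|E\triangle M|\leq A\sqrt\delta .
\end{equation}

If $\delta=0$, then $E=M$ and both integrals in \eqref{eq:PM} vanish. As $h_K(-\nu_0)>h_M(-\nu_0)$, the base of $M$ must lie in $\partial C$, and $\sigma=s_0$ almost everywhere on it. Conversely, let $E$ be as described in Theorem \ref{thm:main}. The hyperplane containing its base supports $C$, so $W_E$ is exactly the base and $J(E)=nmr^{n-1}$. This finishes the proof of Theorem \ref{thm:main}, and proves Theorem \ref{thm:stab} when $\delta=0$.

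\emph{Step 3: most of $W$ is near the base of $M$.} We shall fix a large number $\lambda$ and then a small number $\delta_0>0$, both depending only on $n$, $\rho$ and $m/|K|$. Assume $0<\delta\leq\delta_0$. The Wulff inequality for $K$ gives
$$n|K|^{\frac1n}m^{\frac{n-1}n}\leq P_K(E)\leq nm(1+\delta)+2\rho\,\Hn(W).$$
Since $m<|K|$, it follows for small $\delta_0$ that
\begin{equation}\label{eq:Wbig}
\Hn(W)\geq1/A .
\end{equation}

Let $U_t=\{x:\operatorname{dist}(x,M)<t\}$. By \eqref{eq:close} and the coarea formula, there is $t\in(0,\lambda\sqrt\delta)$ such that $\Hn(\partial^*E\cap\partial U_t)=0$ and the slice of $E$ by $\partial U_t$ has area at most $A/\lambda$. Then
$$P_M(E\cap U_t)+P_M(E\setminus U_t)\leq nm+A\delta+A/\lambda .$$
By the Wulff inequality, the first term is at least $n|E\cap M|\geq nm-A\sqrt\delta$. The convex body $M\subset B_\rho$ has volume $m$, so it contains a ball of radius $1/A$. The second term is therefore at least $P(E\setminus U_t)/A$. We conclude that
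\begin{equation}\label{eq:out}
\Hn(W\setminus U_{\lambda\sqrt\delta})\leq A(\sqrt\delta+1/\lambda).
\end{equation}

Next let $E^+$ and $W^+$ be the parts of $E$ and $W$ in $\{x\cdot\nu_0>s_0+\lambda\sqrt\delta\}$, and let $E^-=E\setminus E^+$. Cut $M$ by a hyperplane $\{\xi\cdot\nu_0=s_0+c\}$ into an upper part $M^+$ and a lower part $M^-$ with $|M^\pm|=|E^\pm|$. Take $\delta_0$ so small that $\lambda\sqrt{\delta_0}\leq r_0/2$. By Lemma \ref{lem:caps} and \eqref{eq:close},
$$|E^+|\geq1/A-A\sqrt\delta,\qquad Ac\geq|M^-|=|E^-|\geq\lambda\sqrt\delta/A-A\sqrt\delta .$$
So for large $\lambda$ and small $\delta_0$, both pieces have positive volume and $c\geq\sqrt\delta$. Apply the Wulff inequality to each piece. The terms on the cut cancel, because $h_{M^-}(\nu_0)+h_{M^+}(-\nu_0)=0$. Since $h_{M^\pm}\leq h_M$, we get
$$nm\leq P_{M^+}(E^+)+P_{M^-}(E^-)\leq P_M(E)-\int_{W^+}(h_M-h_{M^+})(-\nu_C)\,d\Hn .$$
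The last integrand is at least $c-2\rho|\nu_C-\nu_0|$. By \eqref{eq:flat} and \eqref{eq:PM},
\begin{equation}\label{eq:up}
\Hn(W^+)\leq A\delta/c\leq A\sqrt\delta .
\end{equation}

\emph{Step 4: choice of the tangent hyperplane.} The constants in \eqref{eq:Wbig}, \eqref{eq:out} and \eqref{eq:up} do not depend on $\lambda$. Fix $\lambda$ and $\delta_0$ so that the sets in \eqref{eq:out} and \eqref{eq:up} together have less than half the measure of $W$. By Markov's inequality, the points $x_1$ with
\begin{equation}\label{eq:markov}
|\nu_C(x_1)-\nu_0|\,\Hn(W)\leq2\int_W|\nu_C-\nu_0|\,d\Hn
\end{equation}
make up at least half of $W$. So there is a regular point $x_1\in W$ satisfying \eqref{eq:markov} and, with $\nu=\nu_C(x_1)$,
$$|x_1|\leq A,\qquad|x_1\cdot\nu_0-s_0|\leq\lambda\sqrt\delta,\qquad|\nu-\nu_0|\leq A\delta .$$
Set $E^*=M_\nu+(x_1\cdot\nu-s(\nu))\nu$. Its base lies in the tangent hyperplane at $x_1$. By \eqref{eq:lip}, the translation has length at most $A\sqrt\delta$, and $|E^*\triangle M|\leq A\sqrt\delta$. With \eqref{eq:close}, this gives the first estimate in \eqref{eq:stab}. The second follows from \eqref{eq:flat} and \eqref{eq:markov}.

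If $\delta>\delta_0$, the first estimate holds for any choice of $x_1$, with $A_1\geq 4/\delta_0$. For the second we choose $x_1$ as in \eqref{eq:markov}, or arbitrarily if $W$ is a null set. \qed

\section{Deriving trace, affine and two-obstacle inequalities}

\emph{Proof of Theorem \ref{thm:trace}}: We use the target density of Nazaret \cite{Naz}. The facet normals of the polyhedra $C_l$ in \eqref{eq:approx} are normals of $C$ at regular points. So it is enough to prove \eqref{eq:trace} for $C$ as in \eqref{eq:poly}, with the infimum taken over $\nu_1,\dots,\nu_l$.

Let $u=|f|^{p^\sharp}$, so that $F=|f|^{np/(n-p)}$, and normalize $\int_\Om F=1$. For small $\eps>0$, apply Lemma \ref{lem:key} with
$$G(\xi)=\|\xi\|^{-nq}\,\mathbf1_{\{\eps<\|\xi\|<1/\eps\}}.$$
Put
$$s=\min_jc_j=c_{j_0},\qquad I=\int_{\partial C}|f|^{p^\sharp}\,d\Hn,\qquad Y=\int_{\R^n\setminus Q}G^{1-\frac1n}.$$
The set $\R^n\setminus Q$ has $G$-mass $1$ and contains the half space $\{\xi\cdot\nu_{j_0}>s\}$. The function $\|\xi\|^{-nq}$ has infinite integral on every half space through the origin. Hence $s$ is bounded below by a positive number as $\eps\to0$. Since $\R^n\setminus Q\subset\{|\xi|>s\}$, it is also bounded above. As $(n-1)q-n=\beta>0$, homogeneity gives
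\begin{equation}\label{eq:Y}
s^\beta Y\geq\min_jy(\nu_j)-o(1)\qquad(\eps\to0).
\end{equation}

We have $G^{1-1/n}=G\|\xi\|^q$, so $Y=\int_\Om F\|T\|^q$. Also $(p^\sharp-1)q=np/(n-p)$. Thus \eqref{eq:key} and H\"older's inequality yield
$$nY+sI\leq p^\sharp\,\|\nabla f\|_{L^p(\Om)}\,Y^{1/q}.$$
Since $n=\beta(p^\sharp-1)$, the arithmetic-geometric inequality bounds the left side from below by $p^\sharp(\beta Y)^{1-1/p^\sharp}(sI)^{1/p^\sharp}$. Using $\beta p^\sharp=(n-1)q$ and $\frac1p-\frac1{p^\sharp}=\frac1{(n-1)q}$, we arrive at
$$\|\nabla f\|_{L^p(\Om)}\geq\big(\beta^ns^\beta Y\big)^{\frac1{(n-1)q}}\,I^{1/p^\sharp}.$$
Letting $\eps\to0$ and using \eqref{eq:Y} proves \eqref{eq:trace}.

On the half space $\{x\cdot\nu>1\}$, the function $f_0=\|x\|^{-\beta}$ has $\int\|\nabla f_0\|_*^p=\beta^py(\nu)$, and the integral of $f_0^{p^\sharp}$ over the boundary is $\beta y(\nu)$. Its quotient in \eqref{eq:trace} is therefore $(\beta^ny(\nu))^{1/((n-1)q)}$. Cutting off at infinity gives functions in $C_c^1(\R^n)$ whose quotients on this half space approach that value. Concentrating them at a regular point of $\partial C$ with normal $\nu$ shows that the constant cannot be increased. \qed

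\medskip
Because Theorem \ref{thm:main} holds for all $K$, the body can be adapted to $E$, as Zhang \cite{Zha} and Lutwak, Yang and Zhang \cite{LYZ} did in $\R^n$. This gives an exterior form of Petty's projection inequality.

\begin{proposition}
For an admissible set $E\subset\Om$, let
$$\Pi^\circ=\Big\{x\in\R^n:\ \frac12\int_{\partial^*E\cap\Om}|x\cdot\nu_E|\,d\Hn\leq1\Big\}.$$
Then $|E|^{n-1}|\Pi^\circ|\leq2(\kappa_n/\kappa_{n-1})^n$. Equality holds for half of an ellipsoid whose flat side lies in $\partial C$.
\end{proposition}

\begin{proof}
Push the restriction of $\Hn$ to $\partial^*E\cap\Om$ forward by $\nu_E$, and let $\mu$ be the even part of the resulting measure on the sphere. Theorem \ref{thm:main} with $\sigma=0$ gives
$$\int h_K\,d\mu\geq n(|K|/2)^{\frac1n}|E|^{\frac{n-1}n}\qquad\text{whenever }K=-K .$$
Testing with $K+[-te,te]$ and letting $t\to\infty$ shows that $\mu$ is not concentrated on any $e^\perp$. By Minkowski's existence theorem, $\mu$ is the surface area measure of a symmetric convex body $K$. For this body the left side is $n|K|$, so $|E|^{n-1}\leq2|K|^{n-1}$. Moreover $\Pi^\circ$ is the polar projection body of $K$. Petty's inequality $|K|^{n-1}|\Pi^\circ|\leq(\kappa_n/\kappa_{n-1})^n$ concludes the argument; see \cite{Sch} for both theorems. For a unit half ball, $\Pi^\circ$ is the ball of radius $2/\kappa_{n-1}$ and equality holds. The statement is affine invariant.
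\end{proof}

One more cut allows the drop to form a bridge between two solids.

\begin{proposition}
Let $C_1$ and $C_2$ be convex obstacles contained in the two open half spaces determined by a hyperplane. Let $\sigma$ be bounded and Borel on $\partial C_1\cup\partial C_2$, and let $m_i\in(0,|K|)$ be given by \eqref{eq:m} for $C_i$. Define $J$ as before with $C=C_1\cup C_2$. If $m:=m_1+m_2-|K|>0$, then \eqref{eq:main} holds for every admissible $E\subset\R^n\setminus(C_1\cup C_2)$.
\end{proposition}

\begin{proof}
Assume $|E|=m$, and let $E_i$ be the part of $E$ on the same side as $C_i$. Cut $K$ by a parallel hyperplane into corresponding parts $K_i$ with $|K_i|=|E_i|+|K|-m_i$. These volumes do add up to $|K|$. Apply Proposition \ref{prop:Q} to $(E_i,K_i,C_i)$ whenever $|E_i|>0$. The resulting body $Q_i\subset K$ has volume $|K|-m_i$, so $h_{Q_i}(\nu_{C_i})\geq\sigma$ almost everywhere on $\partial C_i$, as in Section 2. Add the inequalities \eqref{eq:Q}. The terms on the cut cancel and $h_{K_i}\leq h_K$, so $J(E)\geq nm$.
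\end{proof}

Equality occurs for the parallel plates $C_1=\{x\cdot e\leq s_1\}$ and $C_2=\{x\cdot e\geq s_2\}$, with adhesion $s_1$ and $-s_2$, and $E=K\setminus(C_1\cup C_2)$.

\section{A generalization to $\R^{n-k}\times\R_+^k$ and application}

Let $0\leq k<n$ and $a_1,\dots,a_k\geq0$. Write points of $\R^n$ as $x=(x',t)$ with $t\in\R^k$, and set
$$\Sigma=\R^{n-k}\times(0,\infty)^k,\qquad\om(x)=t_1^{a_1}\cdots t_k^{a_k},\qquad N=n+a_1+\dots+a_k .$$
For $k=0$ this means $\Sigma=\R^n$, $\om=1$ and $N=n$. Nguyen's fractional dimension $N$ takes the place of $n$ in our main lemma.

\begin{lemma}\label{lem:keyw}
Lemma \ref{lem:key} remains true if $n$ is replaced by $N$ in the exponents and in the first coefficient of \eqref{eq:key}, and all measures are restricted to $\Sigma$ and multiplied by $\om$.
\end{lemma}

\begin{proof}
Intersect $R_j$ with $\Sigma$ and $D_j$ with $\overline\Sigma$, and match their weighted masses. For the Brenier map of a cell, \eqref{eq:MA} and the arithmetic-geometric inequality with weights $1/N$ and $a_i/N$ give, as in \cite{Ng},
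$$\Big(\frac F{G(\nabla\varphi)}\Big)^{\frac1N}=\Big(\det D_A^2\varphi\,\prod_i\Big(\frac{\partial_{t_i}\varphi}{t_i}\Big)^{a_i}\Big)^{\frac1N}\leq\frac1N\Big(\operatorname{Tr}D_A^2\varphi+\sum_ia_i\frac{\partial_{t_i}\varphi}{t_i}\Big).$$
In the integration by parts, replace $\Delta\varphi_\eps$ by
$$\om^{-1}\operatorname{div}(\om\nabla\varphi_\eps)=\Delta\varphi_\eps+\sum_ia_i\frac{\partial_{t_i}\varphi_\eps}{t_i}.$$
This is nonnegative because $\nabla\varphi_\eps\in\overline\Sigma$. For the same reason, the additional boundary term on $\partial\Sigma$ is nonpositive. The divergence theorem applies because $\om$ is continuous on $\overline\Sigma$ and $\nabla\om$ is integrable on bounded subsets of $\Sigma$. The passage to the limit and the cancellation on the walls $H_i\cap\Sigma$ are unchanged.
\end{proof}

From now on the obstacle is a cylinder $C=C'\times\R^k$, and the norm satisfies $\|(-x',t)\|=\|(x',t)\|$. When $k=0$, neither condition is a restriction. Let $p\geq1$, $r_1,r_2>0$ and $0<\theta\leq1$ satisfy
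$$\frac1{r_1}=\theta\Big(\frac1p-\frac1N\Big)+\frac{1-\theta}{r_2}.$$
For an open set $U\subset\Sigma$, denote by $\mathcal G(U)$ the best constant in
$$\|f\|_{L^{r_1}(U,\om)}\leq\mathcal G(U)\,\|\nabla f\|_{L^p(U,\om)}^\theta\,\|f\|_{L^{r_2}(U,\om)}^{1-\theta}$$
over compactly supported Lipschitz functions on $\R^n$. No boundary condition is imposed.

\begin{theorem}\label{thm:GN}
We have $\mathcal G(\Sigma\setminus C)=2^{\theta/N}\,\mathcal G(\Sigma)$.
\end{theorem}

For the Sobolev inequality and for the exponents of Del Pino and Dolbeault, $\mathcal G(\Sigma)$ is computed in \cite{CNV,Ng}. In these cases the exterior constant is therefore explicit.

\begin{proof}
Let $U=\Sigma\setminus C$, let $B$ be the unit ball of the norm, and let $V=\int_{B\cap\Sigma}\om$. Suppose first that $C'$ is a polyhedron. Apply Lemma \ref{lem:keyw} with $G=\mathbf1_B$ and $\int_Uu^{N/(N-1)}\om=V/2$. Each half space $\{\xi\cdot\nu_j>c_j\}$ lies outside $Q$, so it carries weighted $G$-mass at most $V/2$. By symmetry, $\{\xi\cdot\nu_j>0\}$ carries exactly $V/2$. Hence $c_j\geq0$, and by homogeneity
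\begin{equation}\label{eq:L1}
N(V/2)^{\frac1N}\|u\|_{L^{N/(N-1)}(U,\om)}\leq\int_U\|\nabla u\|_*\,\om\,dx .
\end{equation}
By approximation, this holds for every $C'$ and every nonnegative compactly supported Lipschitz function $u$.

We finish with Talenti's rearrangement argument \cite{Tal}. We may assume $f\geq0$. Let $g:(0,\infty)\to[0,\infty)$ be the nonincreasing rearrangement of $f$ with respect to $\om\,dx$ on $U$, and put $I(v)=N(V/2)^{1/N}v^{1-1/N}$. For $0<v<v'$, apply \eqref{eq:L1} to $u=\min\{(f-g(v'))_+,\,g(v)-g(v')\}$. This gives
$$I(v)\big(g(v)-g(v')\big)\leq\int_{U\cap\{g(v')<f<g(v)\}}\|\nabla f\|_*\,\om\,dx .$$
The domain of integration has weighted measure at most $v'-v$. So $g$ is locally Lipschitz and $I|g'|$ is bounded. By H\"older's inequality, $(I|g'|)^p$ is almost everywhere at most the derivative of the nondecreasing function $v\mapsto\int_{U\cap\{f>g(v)\}}\|\nabla f\|_*^p\,\om$.

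Set $f^*(x)=g(v)$, where $v=\frac V2\|x\|^N$. Then $\|\nabla f^*\|_*=I(v)|g'(v)|$, and the map $x\mapsto v$ pushes $\om\,dx$ on $\Sigma$ to $2\,dv$. Consequently
$$\int_\Sigma(f^*)^r\om=2\int_Uf^r\om\quad(r>0),\qquad\int_\Sigma\|\nabla f^*\|_*^p\,\om\leq2\int_U\|\nabla f\|_*^p\,\om .$$
Applying the inequality on $\Sigma$ to $f^*$ gives $\mathcal G(U)\leq2^{\theta/N}\mathcal G(\Sigma)$.

On $\Sigma$ itself, \eqref{eq:L1} holds with $V$ in place of $V/2$ \cite{CRS,Ng}. The same rearrangement then shows that $\mathcal G(\Sigma)$ is approached by functions of $\|x\|$. Concentrate such a function at $(x_0',0)$, where $x_0'$ is a regular point of $\partial C'$. In the limit, each of the three integrals over $U$ is half of the corresponding integral over $\Sigma$. This gives the reverse inequality.
\end{proof}

\end{document}
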